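\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\SL}{SL}

\begin{document}
\title[The Myhill property and equal entropy factors]{On the Myhill property and equal entropy factors of subshifts of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

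\begin{abstract}
A subshift has the Myhill property if all its pre-injective endomorphisms are surjective. We characterise the $\Z$-subshifts of finite type with this property, which are also those satisfying the Garden of Eden theorem. This solves a problem of Ceccherini-Silberstein, Coornaert and Salo and completes their classification. The main step is a necessary and sufficient condition for a mixing subshift of finite type to factor onto another one of the same entropy. It shows that the equal entropy factors conjecture holds for mixing subshifts when the target has a fixed point, and that it is false in general. We also exhibit a Smale space which is Myhill but not Moore, so that the equivalence between surjunctivity and the Moore property does not extend to Smale spaces.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

An endomorphism of a full shift is surjective exactly when it never identifies two configurations that differ in only finitely many places. This is the Garden of Eden theorem of Moore~\cite{moore} and Myhill~\cite{myhill}. It remains true for irreducible subshifts of finite type \cite[Theorem~8.1.16]{LM}, but either implication may fail for reducible ones. Ceccherini-Silberstein, Coornaert and Salo~\cite{CCS} determined when Moore's implication holds and showed that it follows from Myhill's. They left open the problem of characterising the subshifts of finite type for which Myhill's implication holds.

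This paper solves that problem. The main obstacle is already visible for a disjoint union of two mixing subshifts of finite type of equal entropy. Such a union satisfies Myhill's implication if and only if neither piece is a factor of the other. We therefore have to solve the equal entropy factor problem as well.

Let us make this precise. Subshifts are over $\Z$, with finite alphabet and shift map $\sigma$, and SFT stands for subshift of finite type. A \emph{morphism} is a continuous map commuting with $\sigma$. It is \emph{pre-injective} if it separates distinct homoclinic points. A system is \emph{Myhill} if its pre-injective endomorphisms are surjective, \emph{Moore} if its surjective endomorphisms are pre-injective, and \emph{surjunctive} if its injective endomorphisms are surjective. It \emph{satisfies the Garden of Eden theorem} if it is Myhill and Moore. By \cite[Theorem~1.1]{CCS}, for an SFT $X$, surjunctivity and the Moore property are both equivalent to the following condition on the poset of irreducible components:
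\begin{enumerate}
\item[(M1)] all components of $X$ are extremal, and the infinite ones are isolated.
\end{enumerate}

Suppose that (M1) holds. The \emph{blocks} of $X$ are its minimal non-empty clopen invariant subsets. Each of them is either countable or an infinite irreducible component. The union $W$ of the countable blocks has finitely many orbits. Fix $\ell\geq1$ such that $\sigma^\ell$ fixes the set $\Per(W)$ of periodic points of $W$ pointwise. For $a,b\in\Per(W)$, let $[a,b]$ be the set of non-periodic points of $W$ that agree with $a$ far to the left and with $b$ far to the right. Let $m(a,b)$ be the number of $\sigma^\ell$-orbits in $[a,b]$.

Call $n\geq1$ \emph{a period} of a subshift if $\sigma^n$ fixes one of its points. The \emph{global period} of an irreducible SFT is the greatest common divisor of its periods. We write $G_X$ for the dimension module of an SFT $X$, and $\tr_n$ for the trace of the $n$-th power of its defining matrix on a submodule (see Section~\ref{s:modules}). A submodule is \emph{closed} if the quotient is torsion-free as a group. For mixing SFTs $X$ and $Y$, we say that $G_Y$ is an \emph{admissible subquotient} of $G_X$ if it is a quotient of a closed submodule $H\subset G_X$ such that
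\begin{equation}\label{e:adm}
\tr_n G_X=\tr_n H=0\quad\text{whenever $n$ is not a period of $Y$.}
\end{equation}
Only finitely many integers $n$ are involved in \eqref{e:adm}.

Finally, let $C$ be an infinite irreducible component of global period $p$ and let $D$ be a block. Write $D\rightsquigarrow C$ if $D$ factors onto a cyclic permutation of $p$ points and one of the following holds, where $h$ denotes entropy:
\begin{itemize}
\item $h(D)<h(C)$, and every period of $D$ is a period of $C$;
\item $h(D)=h(C)$, and the dimension module of $(C_0,\sigma^q)$ is an admissible subquotient of that of $(D_0,\sigma^q)$. Here $q$ is the global period of $D$, and $C_0$, $D_0$ are cyclic classes of $C$, $D$.
\end{itemize}

\begin{theorem}\label{t:myhill}
For a subshift of finite type $X$, the three statements below are equivalent:
\begin{enumerate}[\rm (a)]
\item $X$ is Myhill;
\item $X$ satisfies the Garden of Eden theorem;
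\item $X$ satisfies {\rm (M1)} together with:
\begin{enumerate}
\item[\rm (M2)] every map $\varphi\colon\Per(W)\to\Per(W)$ that commutes with $\sigma$ and satisfies $m(\varphi a,\varphi b)\geq m(a,b)$ for all $a,b$ is bijective;
\item[\rm (M3)] there is no infinite irreducible component $C$ with $D\rightsquigarrow C$ for some block $D\neq C$.
\end{enumerate}
\end{enumerate}
\end{theorem}

The equivalence of (a) and (b), and the necessity of (M1), are from \cite{CCS}. The heart of the characterisation is the next result.

\begin{theorem}\label{t:factor}
Let $X$ and $Y$ be mixing subshifts of finite type with the same positive entropy. Then $Y$ is a factor of $X$ if and only if $G_Y$ is an admissible subquotient of $G_X$.
\end{theorem}

Kitchens, Marcus and Trow~\cite{KMT} showed that if $Y$ is a factor of $X$, then $G_Y$ is a quotient of a closed submodule of $G_X$. It is also clearly necessary that every period of $X$ be a period of $Y$. The \emph{equal entropy factors conjecture} \cite[Section~7]{Boyle} asserts that these two conditions are sufficient. Ashley~\cite{Ashley} proved this when $G_Y$ is itself a quotient or a closed submodule of $G_X$, and we know of no later general result. What the conjecture misses is the condition on $\tr_nH$ in \eqref{e:adm}. Since \eqref{e:adm} is vacuous when $Y$ has a fixed point, Theorem~\ref{t:factor} and Example~\ref{ex:conj} give the following.

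\begin{corollary}
The equal entropy factors conjecture is true for mixing subshifts of finite type when the target has a fixed point. It is false for some pair of primitive matrices of sizes $6$ and $4$.
\end{corollary}

It is conjectured in \cite[Section~9]{CCS} that Myhill implies Moore, and that Moore is equivalent to surjunctivity, for all Smale spaces. Question~1 there asks whether each surjunctive Smale space is the disjoint union of a non-wandering one and a countable SFT of Cantor-Bendixson rank at most $2$. Irreducible Smale spaces do satisfy the Garden of Eden theorem~\cite{CC}. However, both conjectures fail and the answer to the question is negative.

\begin{theorem}\label{t:smale}
There is a one-dimensional Smale space which is Myhill, hence surjunctive, is not Moore, and has uncountably many wandering points.
\end{theorem}

To prove Theorem~\ref{t:factor}, we realise $G_X$ by an SFT that factors onto $Y$ and then apply Ashley's theorem. We first match the traces of low order and then correct the module by a perturbation of high degree. This general strategy comes from work of Boyle and Handelman~\cite{BH} and of Kim, Ormes and Roush~\cite{KOR} on spectra of non-negative matrices. We also borrow the blowing up of periodic orbits from Boyle~\cite{Boyle83}, the moves on polynomial matrices from Boyle and Wagoner~\cite{BW}, and a rounding device for power series from Harbater~\cite{Harbater}.

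Section~\ref{s:prelim} collects background. Sections~\ref{s:series} and~\ref{s:frames} prepare the algebraic and combinatorial tools for the realisation theorem of Section~\ref{s:construction}. Theorems~\ref{t:myhill} and~\ref{t:factor} are deduced in Section~\ref{s:proofs}. The counterexamples are in Section~\ref{s:examples}, and the last section lists what we leave open.

\section{Preliminaries}\label{s:prelim}

General references for this section are \cite{LM} and \cite{BW}.

\subsection{Subshifts of finite type}
Let $o_n(X)$ be the number of orbits of cardinality $n$ in a subshift $X$. If $X$ is a mixing SFT of entropy $\log\lambda>0$, then $o_n(X)\sim\lambda^n/n$. An irreducible SFT of global period $p$ splits into $p$ clopen \emph{cyclic classes}. These are permuted cyclically by $\sigma$, and each is a mixing SFT under $\sigma^p$. The irreducible components of an SFT are its maximal irreducible subshifts. They are ordered by $C\preceq C'$ if some orbit accumulates on $C$ in the past and on $C'$ in the future. A component is \emph{extremal} if it is minimal or maximal, and \emph{isolated} if it is both. We use the following published results.

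\begin{theorem}\label{t:known}
\begin{enumerate}[\rm (i)]
\item A morphism $\pi$ defined on an irreducible SFT $X$ is pre-injective if and only if $h(\pi(X))=h(X)$. Between irreducible SFTs of equal entropy, a morphism is pre-injective if and only if it is surjective \cite[Theorem~8.1.16, Corollary~4.4.9]{LM}.
\item A subshift $D$ embeds in a mixing SFT $Z$ if $h(D)<h(Z)$ and $o_n(D)\leq o_n(Z)$ for all $n$ \cite{Krieger}.
\item If $X$ and $Z$ are mixing SFTs with isomorphic dimension modules (that is, if they are shift equivalent), then $Z$ is a factor of $X$ \cite{Ashley}.
\end{enumerate}
\end{theorem}

\subsection{Dimension modules}\label{s:modules}
Let $R=\Z[t,t^{-1}]$. Matrices act on row vectors, and a square matrix $L$ over $R$ \emph{presents} the module $R^r/R^rL$. A \emph{dimension module} is a module $G$ presented by $I-tA$ for an integer matrix $A$. Equivalently, $G$ is the direct limit of $\Z^r$ under $A$, with $t^{-1}$ acting as $A$. The \emph{eigenvalues} of $G$ are the non-zero eigenvalues of $A$. We put $\tr_nG=\tr A^n$ and define integers $o_n(G)$ by
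\[
\chi_G:=\det(I-tA)=\prod_{n\geq1}(1-t^n)^{o_n(G)},\qquad\text{so that}\quad \tr_nG=\sum_{d\mid n}d\,o_d(G).
\]
Submodules and torsion-free quotients of $G$ are dimension modules, since each is generated by a lattice invariant under $t^{-1}$. Both $\tr_n$ and $o_n$ are additive in short exact sequences. If $X$ is the edge shift of a non-negative matrix $A$, then $I-tA$ presents its dimension module $G_X$, which is a conjugacy invariant, and $o_n(G_X)=o_n(X)$.

\subsection{Graphs}
Our graphs are finite and directed, multiple edges are allowed, and each edge $e$ has an integer length $|e|\geq1$. A \emph{loop} is an edge from a vertex to itself. The \emph{matrix} $M$ of a graph has entries $M_{cc'}=\sum_{e\colon c\to c'}t^{|e|}$. The graph \emph{presents} the edge shift $X$ obtained by subdividing its edges into edges of length one. Then $I-M$ presents $G_X$.

Let $e\colon c\to c'$ be an edge with $c\neq c'$. To \emph{expand $e$ forwards} is to replace it by the edges $ef$, of length $|e|+|f|$, where $f$ runs over the edges leaving $c'$. This changes only the edges leaving $c$. To \emph{expand $e$ backwards} is to replace it by the edges $fe$, where $f$ runs over the edges entering $c$. This changes only the edges entering $c'$. Neither operation removes a loop or changes the conjugacy class of the subshift. We always discard vertices lying on no bi-infinite path.

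\begin{lemma}\label{l:loops}
Let $Y$ be a mixing SFT of entropy $\log\lambda$, let $1<\kappa<\lambda$, and let $Y'\subsetneq Y$ be a non-empty subshift. Then $Y$ is presented by a graph with edges of length one and a vertex $c_0$ not visited by $Y'$. There are infinitely many first return paths at $c_0$. Some finite set of them has lengths with greatest common divisor $1$ and generating polynomial $k$ with $k(1/\kappa)>1$. The coefficient of $t^n$ in $1/(1-k)$ exceeds $\kappa^n$ for large $n$.
\end{lemma}

\begin{proof}
A word of $Y$ that does not appear in $Y'$ gives $c_0$ in a higher block presentation. Some cycle avoids $c_0$, so there are infinitely many first return paths. Their lengths have greatest common divisor $1$ since $Y$ is mixing, and their generating series equals $1$ at $1/\lambda$. Any large enough finite set of them will therefore do. The last assertion is the renewal theorem.
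\end{proof}

In particular, the concatenations of these finitely many paths form a proper mixing SFT in $Y$ of entropy greater than $\log\kappa$.

\section{Convergent integral Laurent series}\label{s:series}

Fix $0<\rho<1$. Let $\Lambda$ be the ring of series $f=\sum f_nt^n\in\Z((t))$ with radius of convergence greater than $\rho$. Give it the submultiplicative norm $\|f\|=\sum|f_n|\rho^n$. Truncation shows that $R$ is dense in $\Lambda$. An integer polynomial with constant term $1$ and no zero in $|t|\leq\rho$ is a unit of $\Lambda$.

\begin{lemma}\label{l:dense}
The group $\SL_r(R)$ is dense in $\SL_r(\Lambda)$.
\end{lemma}

\begin{proof}
For $g\in\Lambda\setminus\{0\}$, let $\nu(g)$ be the pair formed by the absolute value of the lowest coefficient of $g$ and the number $d$ of its zeros in $0<|t|\leq\rho$, counted with multiplicity. Order these pairs lexicographically. We claim that each $f\in\Lambda$ is congruent modulo $g\Lambda$ to some $f'$ with $f'=0$ or $\nu(f')<\nu(g)$.

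Suppose first that $f/g\in\Q((t))$ has a non-integral coefficient. Truncate $f/g$ at the first such coefficient and replace that coefficient by its integer part. This gives $q\in R$ such that the lowest coefficient of $(f-qg)/g$ lies in $(0,1)$. We take $f'=f-qg$.

Suppose now that $f/g\in\Z((t))$. Let $P$ be the real polynomial of degree less than $d$ that interpolates $f$ at the $d$ zeros of $g$. If $P=0$, then $f/g\in\Lambda$ and we take $f'=0$. Otherwise, let $g_0=1+\cdots$ be $g$ divided by its lowest term, and consider
\[
q=\frac Pg\exp\Big(g_0\sum_{n\geq0}b_nt^n\Big),\qquad b_n\in\mathbb R.
\]
Choose $b_0$ so that the lowest coefficient of $q$ is $\pm1$. For $n\geq1$, changing $b_n$ by $x$ changes the $n$-th coefficient after the lowest by $\pm x$ and leaves the earlier ones fixed. We can thus choose $b_n\in[-1/2,1/2]$ successively so that $q\in\Z((t))$. The exponential is holomorphic near $|t|\leq\rho$, so $f'=qg$ belongs to $\Lambda$. Its lowest coefficient is that of $g$ up to sign, and it has at most $\deg P<d$ zeros in the punctured disc. Moreover, $(f-f')/g=f/g-q$ has integer coefficients. It has no pole in $0<|t|\leq\rho$, because $g_0$ divides the exponential minus $1$. Hence $f-f'\in g\Lambda$, which proves the claim.

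The values of $\nu$ are well ordered, so Euclid's algorithm terminates in $\Lambda$. Consequently, every element of $\SL_r(\Lambda)$ is a product of elementary matrices. It remains to approximate the off-diagonal entry of each factor by an element of $R$.
\end{proof}

\section{Frames}\label{s:frames}

A \emph{frame} is a non-empty finite set $F$ with a partition into \emph{cells} and a coarser partition into \emph{bundles}. A \emph{transversal} is a subset consisting of one point from each cell of a single bundle. A \emph{cut} is a union of cells, one from each bundle. We identify transversals $\alpha$ with their indicator row vectors and cuts $\beta$ with their indicator column vectors. Then $\alpha\beta=1$, and every point lies in some transversal and in some cut. (Such families of rows and columns are familiar from the theory of unambiguous automata~\cite{BPR}.)

Let $\HH_F$, $\UU_F$ and $\VV_F$ be the groups generated, respectively, by the transversals, the differences of transversals, and the differences of cuts.

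\begin{lemma}\label{l:frame}
The groups $\HH_F$ and $\VV_F$ are the annihilators of each other, and $\HH_F=\Z\alpha\oplus\UU_F$ for any transversal $\alpha$. Let $\pi$ be a permutation of $F$ preserving both partitions. Let $\chi^1,\chi^2,\chi^3$ be the determinants of $I-s\pi$ on the permutation modules of bundles, cells and points. Then the determinants of $I-s\pi$ on $\Z^F/\HH_F$ and on $\UU_F$ are, respectively,
\begin{equation}\label{e:dets}
\frac{\chi^2}{\chi^1}\qquad\text{and}\qquad\frac{\chi^3\chi^1}{(1-s)\chi^2}.
\end{equation}
\end{lemma}

\begin{proof}
The group $\VV_F$ consists of the integer vectors that are constant on cells and whose cell values add up to $0$ in each bundle. It is thus a direct summand. Its annihilator consists of the vectors whose sum over a cell depends only on the bundle, and so contains $\HH_F$. After subtracting a combination of transversals, such a vector has sum $0$ on each cell. It is then a combination of differences of two points in one cell, and each of these is a difference of transversals. So the annihilator is $\HH_F$. Pairing with a cut gives $\HH_F=\Z\alpha\oplus\UU_F$. Finally, $\Z^F/\HH_F$ is dual to $\VV_F\cong\ker(\Z^{\rm cells}\to\Z^{\rm bundles})$, and $\pi$ acts trivially on $\HH_F/\UU_F$. This gives \eqref{e:dets}.
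\end{proof}

For each frame we fix an \emph{adapted basis} of $\Z^F$. It consists of a \emph{$V$-part} lifting a basis of $\Z^F/\HH_F$, a \emph{$Y$-part} reduced to one transversal, and a \emph{$U$-part} which is a basis of $\UU_F$.

Let $F$ and $F'$ be frames. A non-negative integer $F\times F'$ matrix is \emph{compatible} if it sends every transversal of $F$ to a transversal of $F'$. For instance, $\beta\alpha$ is compatible for every cut $\beta$ of $F$ and transversal $\alpha$ of $F'$. So is the matrix of a permutation $\pi$ as in Lemma~\ref{l:frame}. A \emph{switch} is a matrix of one of the forms
\[
\mathbf e_i(\alpha'-\alpha)\qquad\text{or}\qquad(\beta'-\beta)\mathbf e_j^{\mathsf T}.
\]
Here $\mathbf e_i,\mathbf e_j$ are the unit column vectors of points $i\in F$ and $j\in F'$, while $\alpha,\alpha'$ are transversals of $F'$ and $\beta,\beta'$ are cuts of $F$.

\begin{lemma}\label{l:switch}
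\begin{enumerate}[\rm (i)]
\item For every switch $S$, there are a cut $\beta$ and a transversal $\alpha$ such that $\beta\alpha+S$ is compatible.
\item Every integer matrix $\Delta$ with $\HH_F\Delta\subset\UU_{F'}$ is a sum of switches. The number of switches needed is at most a constant, depending only on $F$ and $F'$, times the largest absolute value of an entry of $\Delta$ in the adapted bases.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $S=\mathbf e_i(\alpha'-\alpha)$, take any cut $\beta$ containing $i$. The sum is non-negative and sends each transversal to $\alpha$ or $\alpha'$. If $S=(\beta'-\beta)\mathbf e_j^{\mathsf T}$, take any transversal $\alpha$ containing $j$. The sum is non-negative and sends each transversal to $\alpha$.

(ii) In the adapted bases, $\Delta$ is an integer combination of matrix units $yx$. Here $y$ is a vector of the dual basis for $F$, $x$ is a basis vector for $F'$, and either $y\in\HH_F^\perp=\VV_F$ or $x\in\UU_{F'}$. The negative of a switch is a switch, so each of the finitely many matrices $\pm yx$ is a sum of switches.
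\end{proof}

Suppose that each vertex $c$ of a graph carries a frame $F_c$, and each edge $e\colon c\to c'$ a compatible $F_c\times F_{c'}$ matrix $\Phi_e$. The associated \emph{cover} is the graph with vertex set $\bigsqcup_cF_c$ that has $(\Phi_e)_{ij}$ edges of length $|e|$ from $i$ to $j$ above $e$.

\begin{lemma}\label{l:cover}
The projection from the subshift of the cover to that of the graph is pre-injective.
\end{lemma}

\begin{proof}
The product of the matrices $\Phi_e$ along a path is compatible. Its entries are at most $1$, since every point lies in a transversal. Hence a finite path has at most one lift with given endpoints.
\end{proof}

\section{Construction of an extension with prescribed module}\label{s:construction}

\begin{theorem}\label{t:realise}
Let $Y$ be a mixing SFT of entropy $\log\lambda>0$. Let $G$ be a dimension module with closed submodules $U\subset H$ such that $H/U\cong G_Y$, and put $V=G/H$. Assume that
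\begin{enumerate}[\rm (R1)]
\item all eigenvalues of $U$ and $V$ have modulus less than $\lambda$;
\item $o_n(G)\geq0$ for all $n$;
\item $\tr_nU=\tr_nV=0$ whenever $n$ is not a period of $Y$.
\end{enumerate}
Then there are a mixing SFT $Z$ with $G_Z\cong G$ and a pre-injective factor map $Z\to Y$.
\end{theorem}

The proof takes up this section. The subshift $Z$ will be a cover of a presentation of $Y$. Frames placed on short periodic orbits will produce the low order traces of $U$ and $V$, and switches placed on long paths will do the rest.

Choose $1<\mu<1/\rho<\kappa<\lambda$ such that $\mu$ bounds the moduli of the eigenvalues of $U$ and $V$. Let $\Lambda$ be the ring of Section~\ref{s:series}. Put $u_n=o_n(U)$ and $v_n=o_n(V)$. These integers are $O(\mu^n)$. A divisor of a non-period is a non-period, so (R3) and M\"obius inversion give $u_n=v_n=0$ unless $n$ is a period of $Y$. Let $I-tA_U$ and $I-tA_V$ present $U$ and $V$, where $A_U$ and $A_V$ are integer matrices. We may pad them with zeros, and we take them of a common size $r\geq1$.

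\medskip\noindent{\bf Step 1. A first presentation of $Y$.}
Take a proper mixing SFT $Y_1\subset Y$ of entropy greater than $\log\mu$. Choose $n_0$ such that $o_n(Y_1)>|u_n|+|v_n|$ for all $n\geq n_0$. Apply Lemma~\ref{l:loops} to the union of $Y_1$ and the orbits of $Y$ of cardinality less than $n_0$. Let $\Gamma'$ be the subgraph induced on the vertices other than $c_0$, and let $p_n$ be the number of orbits of cardinality $n$ in its subshift. Then every period of $Y$ is a period of this subshift, and
\begin{equation}\label{e:pn}
p_n+u_n+v_n\geq0\quad\text{for all }n.
\end{equation}
Indeed, for $n<n_0$ the left-hand side is $o_n(G)$, and for $n\geq n_0$ we have $p_n\geq o_n(Y_1)$.

Repeatedly expand forwards all edges from $c_0$ to other vertices. This turns the first return paths at $c_0$, up to any given length, into loops, and it leaves the cycles of $\Gamma'$ untouched. We continue until the loops include the finite set given by Lemma~\ref{l:loops} and two more of length at least $2$. We subdivide these two loops by new vertices $c_1$ and $c_2$. From now on, $k$ denotes the generating polynomial of all remaining loops at $c_0$. There are at least two of them, and $k$ has the properties stated in Lemma~\ref{l:loops}. These loops, and the two edges joining $c_0$ and $c_2$, stay as they are through Step~5.

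\medskip\noindent{\bf Step 2. The frame at $c_1$ and the choice of $N$.}
Let $F_{c_1}$ have one bundle, made of $r$ cells with two points and one cell with one point. The $V$-part and the $U$-part of its adapted basis both have $r$ elements. Let $J_V$ and $J_U$ be the diagonal matrix units at the first vectors of these two parts. By Lemma~\ref{l:switch}, there is a constant $C_1$ such that each of $\pm J_V,\pm J_U$ is a sum of at most $C_1$ switches.

Expanding an edge $c_1\to c_0$ forwards increases the number of such edges, and so does expanding an edge $c_0\to c_1$ backwards. After doing this often enough, we can mark the edges $c_1\to c_0$ by cuts and the edges $c_0\to c_1$ by transversals so that every cut and every transversal of $F_{c_1}$ occurs. These marked edges stay as they are through Step~5.

For vertices $c,c'\neq c_0$, a \emph{passage} from $c$ to $c'$ is a path made of an edge $c\to c_0$, any number of loops at $c_0$, and an edge $c_0\to c'$. If its first and last edges are marked $\beta$ and $\alpha$, its \emph{type} is $(\beta,\alpha)$. By Lemma~\ref{l:loops} and $\kappa>1/\rho>\mu$, we can choose $N$ such that
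\begin{equation}\label{e:tail}
\sum_{n\geq N}(|u_n|+|v_n|)\log\frac1{1-\rho^n}<\frac14
\end{equation}
and such that, for each $n\geq N$, there are at least $2C_1\rho^{-n}$ passages from $c_1$ to $c_1$ of length $n$ and of each type.

\medskip\noindent{\bf Step 3. Frames for the short orbits.}
Let $\PP$ be the set of orbits of cardinality less than $N$ in the subshift of $\Gamma'$. For each $\gamma\in\PP$ we construct finite sets $S^1_\gamma,S^2_\gamma,S^3_\gamma$, each with a permutation, and equivariant surjections $S^3_\gamma\to S^2_\gamma\to S^1_\gamma$. These define a frame $F_\gamma=S^3_\gamma$, with cells indexed by $S^2_\gamma$ and bundles indexed by $S^1_\gamma$, and a permutation $\pi_\gamma$ preserving both partitions.

Start with one fixed point in $S^1_\gamma$ and one in $S^2_\gamma$. For each period $n<N$ of $Y$, choose one $\gamma\in\PP$ with $|\gamma|$ dividing $n$. Add to $S^1_\gamma$, $S^2_\gamma$ and $S^3_\gamma$, respectively,
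\[
\max(-v_n,0),\qquad\max(v_n,0),\qquad p_n+u_n+v_n
\]
cycles of length $n/|\gamma|$, which is possible by \eqref{e:pn}. Map all of $S^3_\gamma$ to the initial fixed point of $S^2_\gamma$, and all of $S^2_\gamma$ to that of $S^1_\gamma$. To obtain surjections, let $L\geq N$ be a common multiple of all the cycle lengths. Add to $S^2_\gamma$ an $L$-cycle above each cycle of $S^1_\gamma$. Then add to $S^3_\gamma$ an $L$-cycle above each cycle of $S^2_\gamma$.

Let $\theta_V$ and $\theta_U$ be the products over $\gamma\in\PP$ of the determinants of $I-t^{|\gamma|}\pi_\gamma$ on $\Z^{F_\gamma}/\HH_{F_\gamma}$ and on $\UU_{F_\gamma}$. We have $\prod_\gamma(1-t^{|\gamma|})=\prod_{n<N}(1-t^n)^{p_n}$. So \eqref{e:dets} gives
\[
\theta_V=\prod_{n<N}(1-t^n)^{v_n}\prod_\gamma(1-t^{L|\gamma|})^{j_\gamma},\qquad
\theta_U=\prod_{n<N}(1-t^n)^{u_n}\prod_\gamma(1-t^{L|\gamma|})^{j'_\gamma},
\]
with integers $j_\gamma,j'_\gamma$ independent of $L$. Put $\delta_V=\chi_V/\theta_V$ and $\delta_U=\chi_U/\theta_U$, which belong to $\Lambda$. By \eqref{e:tail}, their logarithms have norm less than $1/2$ when $L$ is large. We fix such an $L$. Since $e^{1/2}-1<1$, we get
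\begin{equation}\label{e:delta}
\delta_V\equiv\delta_U\equiv1\pmod{t^N},\qquad\|\delta_V-1\|<1,\qquad\|\delta_U-1\|<1.
\end{equation}

\medskip\noindent{\bf Step 4. A first cover.}
Split the vertices of $\Gamma'$ so that they record the last $2N$ edges followed since the path last entered $\Gamma'$ (all of these edges, if there are fewer). This is a conjugacy. Two sequences with periods less than $N$ coincide if they agree at $2N$ consecutive places. Hence the orbits in $\PP$ become simple cycles with disjoint vertex sets. Forward expansions along these cycles turn them into loops. We thus get distinct vertices $c_\gamma\notin\{c_0,c_1,c_2\}$, for $\gamma\in\PP$, each with a distinguished loop of length $|\gamma|$.

If some vertex has no edge to $c_0$, then one such vertex has an edge to a vertex that does. Expand that edge forwards, and repeat until every vertex has an edge to $c_0$. In the same way, backward expansions give every vertex an edge from $c_0$. Finally, multiply the edges between each $c_\gamma$ and $c_0$ as in Step~2. None of these operations affects the loops at $c_0$ or the edges joining $c_0$ to $c_1$ and $c_2$. Call the resulting graph $\Gamma$ and its matrix $B$.

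Give $c_\gamma$ the frame $F_\gamma$, keep the frame at $c_1$, and give all other vertices one-point frames. For $c\neq c_0$, let the matrices $\Phi_e$ of the edges $c\to c_0$ be cuts of $F_c$, and those of the edges $c_0\to c$ be transversals of $F_c$. We do this so that all cuts and transversals occur, and at $c_1$ we use the marks of Step~2. The distinguished loop at $c_\gamma$ gets the matrix of $\pi_\gamma$. Every other edge gets some matrix of the form $\beta\alpha$.

Let $M_0$ be the matrix of the cover. Use the adapted bases, listing first all $V$-parts, then all $Y$-parts, then all $U$-parts. By compatibility, $I-M_0$ becomes
\[
T_0=\begin{pmatrix}K_V&E_1^0&E_3^0\\0&I-B&E_2^0\\0&0&K_U\end{pmatrix}.
\]
A matrix $\beta\alpha$ kills differences of transversals, and its image is spanned by a transversal. So only the distinguished loops contribute to $I-K_V$ and $I-K_U$. Therefore $\det K_V=\theta_V$ and $\det K_U=\theta_U$, and both matrices are block diagonal with an identity block at $c_1$.

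Passages of every type now exist between any two vertices $c,c'\neq c_0$. For each type, the number of those of length $n$ eventually exceeds any constant times $\rho^{-n}$. By Lemma~\ref{l:switch}(ii), we can fix $N'\geq N$ with the following property. Let $n\geq N'$, and let $\Delta'$ be an integer matrix with $\HH_{F_c}\Delta'\subset\UU_{F_{c'}}$ whose entries in the adapted bases have absolute value at most $2\rho^{-n}$. Then $\Delta'$ is a sum of switches, fewer in number than the passages from $c$ to $c'$ of length $n$ and of any given type.

Call a matrix over $\Lambda$ \emph{small} if its entries have norm less than $\rho^{N'}$. Such entries have no term of degree at most $N'$, and their coefficients of degree $n$ are at most $\rho^{-n}$ in absolute value.

\medskip\noindent{\bf Step 5. A presentation of $G$ close to $T_0$.}
Pad $A_U$ to the size of $K_U$. The matrix $I-tA_U$ is invertible over $\Lambda$, and $K_U+(\delta_U-1)J_U$ has the same determinant $\chi_U$. Apply Lemma~\ref{l:dense} to $(K_U+(\delta_U-1)J_U)(I-tA_U)^{-1}$. We obtain a matrix $S$ over $R$ of determinant $1$ such that $L_U=S(I-tA_U)$ differs from $K_U+(\delta_U-1)J_U$ by a small matrix. The matrix $L_U$ presents $U$ and is invertible over $\Lambda$. Construct $L_V$ in the same way.

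Lifting generators and relations along $U\subset H\subset G$ gives a presentation of $G$ of the form
\[
T=\begin{pmatrix}L_V&E_1&E_3\\0&I-B&E_2\\0&0&L_U\end{pmatrix}.
\]
We now adjust the $E_i$ by row and column operations over $R$, which do not change the module.

The entries of $I-B$ at $(c_0,c_2)$ and $(c_2,c_0)$ are units of $R$. Adding multiples of column $c_2$ to the $U$-columns, we make row $c_0$ of $E_2-E_2^0$ vanish. Adding multiples of row $c_2$ to the $V$-rows, we make column $c_0$ of $E_1-E_1^0$ vanish.

Next, let $C$ be a long truncation of $(E_2-E_2^0)L_U^{-1}$. A row operation replaces $E_2$ by $E_2-CL_U$ and changes nothing else. After it, $E_2-E_2^0$ is small, and its row $c_0$ is still zero. Likewise, a column operation using $L_V$ makes $E_1-E_1^0$ small and keeps its column $c_0$ zero. A last row operation using $L_U$ makes $E_3-E_3^0$ small.

The matrix $\Delta=T_0-T$ has entries in $R$, and
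\begin{equation}\label{e:Delta}
\Delta=(1-\delta_V)J_V+(1-\delta_U)J_U+(\text{a small matrix}).
\end{equation}
Its row and column at $c_0$ vanish. It is block upper triangular with zero middle block. Hence, writing $\Delta=\sum_nt^n\Delta_n$, the $(c,c')$ block of each $\Delta_n$ sends $\HH_{F_c}$ into $\UU_{F_{c'}}$.

\medskip\noindent{\bf Step 6. The final cover.}
By \eqref{e:delta} and \eqref{e:Delta}, we have $\Delta_n=0$ for $n<N$. For $N\leq n<N'$, the matrix $\Delta_n$ is a sum of at most $2C_1\rho^{-n}$ switches at $(c_1,c_1)$. For $n\geq N'$, its entries have absolute value at most $2\rho^{-n}$. The choices of $N$ and $N'$ thus allow us to decompose every block of every $\Delta_n$ into switches, and to assign distinct passages to all these switches as follows. A switch in the $(c,c')$ block of $\Delta_n$ receives a passage from $c$ to $c'$ of length $n$, of the type provided by Lemma~\ref{l:switch}(i). Only finitely many passages are used. Choose $m$ larger than the number of loops in any of them.

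Perform $m$ rounds of forward expansions of all edges $c\to c_0$ with $c\neq c_0$. Give each new edge the product of the matrices along the path that it represents. Each assigned passage, of type $(\beta,\alpha)$, is now a single edge with matrix $\beta\alpha$. Add to this matrix the corresponding switch. All matrices remain compatible, so they define a cover of a presentation of $Y$. Let $M$ be its matrix and $Z$ its subshift.

Return to the standard bases and list $c_0$ last. With $\Sigma=1+k+\dots+k^{m-1}$, we have
\[
M_0+\Delta=\begin{pmatrix}D&P\\Q&k\end{pmatrix},\qquad
M=\begin{pmatrix}D+P\Sigma Q&Pk^m\\Q&k\end{pmatrix}
\]
for suitable blocks $D,P,Q$. It follows that
\[
I-M=\begin{pmatrix}I&P\Sigma\\0&1\end{pmatrix}(I-M_0-\Delta).
\]
The last factor is $T$ in the adapted bases, so $G_Z\cong G$. All entries of $P$ and $Q$ are non-zero, because every point of a frame lies in a cut and in a transversal. The lengths of the loops at $c_0$ have greatest common divisor $1$. Hence $Z$ is mixing, and its entropy is $\log\lambda$ by (R1). The projection $Z\to Y$ is pre-injective by Lemma~\ref{l:cover}, and so surjective by Theorem~\ref{t:known}(i). This proves Theorem~\ref{t:realise}.\qed

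\section{Proofs of the main results}\label{s:proofs}

\subsection{Proof of Theorem~\ref{t:factor}}
Suppose that $H\subset G_X$ is a closed submodule that satisfies \eqref{e:adm} and maps onto $G_Y$, with kernel $U$. We apply Theorem~\ref{t:realise} to $G=G_X$. Condition (R1) holds because the Perron eigenvalue of $G_X$ is simple, strictly dominant, and an eigenvalue of $G_Y$. Condition (R2) holds because $o_n(G_X)=o_n(X)$. Condition (R3) follows from \eqref{e:adm} by additivity of traces. We get a mixing SFT $Z$ with $G_Z\cong G_X$ that factors onto $Y$. By Theorem~\ref{t:known}(iii), $X$ factors onto $Z$, and hence onto $Y$.

For the converse, we construct a subquotient as in \cite{KMT} and keep track of its traces. After recoding, $X$ and $Y$ are the edge shifts of primitive matrices $A$ and $B$ with spectral radius $\lambda$, and the factor map comes from a graph homomorphism. Let $F_c$ be the set of vertices above a vertex $c$ of $B$. For an edge $e\colon c\to c'$, let $A_e$ be the $F_c\times F_{c'}$ matrix counting the edges above $e$. The factor map is pre-injective by Theorem~\ref{t:known}(i). So the product $A_w$ along any path $w$ has entries in $\{0,1\}$.

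Let $\xi$ and $\eta$ be positive right eigenvectors of $A$ and $B$. For a row vector $x$ supported on $F_c$, put $\omega(x)=x\xi/\eta_c$. Then
\[
\omega(x)=\sum_{e\colon c\to c'}\frac{\eta_{c'}}{\lambda\eta_c}\,\omega(xA_e),
\]
where the sum is over all edges leaving $c$. The weights are positive and add up to $1$. The rows of the matrices $A_w$ form a finite set, stable under the $A_e$. The rows on which $\omega$ is maximal are therefore sent by each $A_e$ to rows on which it is maximal. By irreducibility, there are such rows above every vertex $c$. Let $\HH_c$ be the group of integer vectors in their rational span.

We have $\HH_cA_e\subset\HH_{c'}$, and $\omega(xA_e)=\omega(x)$ on $\HH_c$. The groups $\omega(\HH_c)$ are infinite cyclic and increase along edges, so they are all equal. Rescaling $\xi$, we may assume that they equal $\Z$. Thus $\bigoplus_c\HH_c$ is an $A$-invariant direct summand, and $\omega$ maps it onto $\bigoplus_c\Z$, intertwining $A$ and $B$. Its direct limit is a closed submodule $H\subset G_X$ that maps onto $G_Y$.

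If $n$ is not a period of $Y$, the graph of $B$ has no closed path of length $n$. Then all diagonal blocks $F_c\times F_c$ of $A^n$ vanish. So $A^n$ has trace zero both on the whole space and on $\bigoplus_c\HH_c$, which is \eqref{e:adm}.\qed

\subsection{Two auxiliary results}
In this subsection, $X$ is an SFT satisfying (M1). Its blocks are the subshifts of the connected components of a presenting graph. A non-periodic path in $W$ follows one cycle in the past and another in the future, and in between it visits no vertex twice. This is why $W$ has finitely many orbits (compare \cite[Lemma~7.1]{CCS}). The homoclinicity classes of $W$ are the single periodic points and the non-empty sets $[a,b]$.

\begin{proposition}\label{p:blocks}
Let $C$ be an infinite irreducible component of $X$ and let $D$ be a block. There is a pre-injective morphism $D\to C$ if and only if $D\rightsquigarrow C$.
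\end{proposition}

\begin{proof}
Let $p$ be the global period of $C$. Both conditions imply that $D$ factors onto a cycle of $p$ points. Both also imply $h(D)\leq h(C)$, by Theorem~\ref{t:known}(i) and because countable blocks have entropy zero. We therefore assume these two facts. Put $q=p$ if $h(D)<h(C)$. Otherwise, let $q$ be the global period of $D$, which is a multiple of $p$. Let $D_0$ be a fibre of a factor map from $D$ onto a cycle of $q$ points, and let $C_0$ be a cyclic class of $C$.

A morphism $\psi\colon(D_0,\sigma^q)\to(C_0,\sigma^q)$ extends to $D$ by $\sigma^jx\mapsto\sigma^j\psi(x)$. The extension is pre-injective if and only if $\psi$ is, since homoclinic points lie in the same set $\sigma^jD_0$.

Suppose that $h(D)=h(C)$. Any morphism $D\to C$ sends the mixing system $(D_0,\sigma^q)$ into one cyclic class, so it is such an extension up to a power of $\sigma$. The statement then follows from Theorems~\ref{t:known}(i) and~\ref{t:factor}.

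Suppose that $h(D)<h(C)$. The condition on periods is clearly necessary. It passes to $(D_0,\sigma^p)$ and $(C_0,\sigma^p)$, so for sufficiency we may assume that $C$ is mixing. Choose $n_0$ with $o_n(D)\leq o_n(C)$ for all $n\geq n_0$, and put
\[
U=\bigoplus_{n<n_0}\big(R/(1-t^n)\big)^{o_n(D)},\qquad G=H=G_C\oplus U.
\]
Every period of $D$ is a period of $C$, so Theorem~\ref{t:realise} applies with $Y=C$. (This special case is Boyle's covering lemma~\cite{Boyle83}.) It gives a mixing SFT $Z$ with a pre-injective factor map onto $C$, such that $o_n(Z)\geq o_n(D)$ for all $n$. By Theorem~\ref{t:known}(ii), $D$ embeds in $Z$, and the composite $D\to Z\to C$ is pre-injective.
\end{proof}

The next proof reduces $W$ to a finite structure, in the spirit of \cite{ST}.

\begin{proposition}\label{p:countable}
The subshift $W$ is Myhill if and only if {\rm (M2)} holds.
\end{proposition}

\begin{proof}
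Assume (M2). Let $\tau$ be a pre-injective endomorphism of $W$ and let $\varphi$ be its restriction to $\Per(W)$. If $x\in[a,b]$, then $x$ and $\sigma^\ell x$ are distinct and homoclinic, so $\tau(x)$ is not periodic. Hence $\tau$ injects $[a,b]$ into $[\varphi a,\varphi b]$, commuting with $\sigma^\ell$. This gives $m(\varphi a,\varphi b)\geq m(a,b)$, so $\varphi$ is bijective. Summing over all pairs shows that these inequalities are equalities. Therefore $\tau$ maps each $[a,b]$ onto $[\varphi a,\varphi b]$, and $\tau$ is surjective.

Conversely, let $\varphi$ be a non-bijective map that commutes with $\sigma$ and satisfies the inequalities in (M2). Choose one pair $(a,b)$ in each $\sigma$-orbit of pairs. Its stabiliser is generated by $\sigma^j$ for a divisor $j$ of $\ell$. The map $\sigma^j$ acts freely on $[a,b]$ and on $[\varphi a,\varphi b]$, with $m(a,b)j/\ell$ and $m(\varphi a,\varphi b)j/\ell$ orbits respectively. So there is an injection $[a,b]\to[\varphi a,\varphi b]$ commuting with $\sigma^j$. These injections and $\varphi$ extend to a map $\tau\colon W\to W$ that commutes with $\sigma$ and is injective on homoclinicity classes.

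Since $W$ has finitely many orbits, continuity need only be tested on sequences $\sigma^{n_i}x$ with $x\in[a,b]$, $n_i\to\pm\infty$, and $n_i$ constant modulo $\ell$. There it holds because $\tau(x)\in[\varphi a,\varphi b]$. Finally, $\tau$ sends non-periodic points to non-periodic points, so its image misses a periodic point.
\end{proof}

\subsection{Proof of Theorem~\ref{t:myhill}}
A Myhill SFT is surjunctive. By \cite[Theorem~1.1]{CCS}, it is then Moore and satisfies (M1). Thus (a) and (b) are equivalent, and we may assume (M1).

If (M2) fails, Proposition~\ref{p:countable} gives a pre-injective, non-surjective endomorphism of $W$. If (M3) fails, Proposition~\ref{p:blocks} gives a pre-injective morphism $D\to C$ with $D\neq C$. In either case, extend the map by the identity on the remaining blocks. Homoclinic points lie in the same block, so the extension is pre-injective. It is not surjective, and hence (a) implies (c).

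Assume (c), and let $\tau$ be a pre-injective endomorphism of $X$. The preimage of a block is clopen and invariant, so $\tau$ maps each block $D$ into a single block $D'$. If $D'$ is an infinite irreducible component, then $D=D'$ by Proposition~\ref{p:blocks} and (M3). In particular, $\tau(W)\subset W$, and so $\tau(W)=W$ by Proposition~\ref{p:countable}. If $D$ is an infinite irreducible component, then $h(\tau(D))=h(D)>0$. So $D'$ is uncountable, whence $D'=D$, and $\tau(D)=D$ by Theorem~\ref{t:known}(i). Thus $\tau$ is surjective.\qed

\section{Examples}\label{s:examples}

\begin{example}[Failure of the equal entropy factors conjecture]\label{ex:conj}
Let $X$ and $Y$ be the edge shifts of the primitive matrices
\[
A=\begin{pmatrix}
0&3&3&3&0&0\\3&0&3&3&0&0\\1&1&0&3&2&2\\1&1&3&0&2&2\\0&0&1&1&0&1\\2&2&5&5&1&0
\end{pmatrix},\qquad
B=\begin{pmatrix}0&3&3&3\\3&0&3&3\\3&3&0&3\\3&3&3&0\end{pmatrix}.
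\]
The eigenvalues of $B$ are $9,-3,-3,-3$. The matrix $A$ has the following left eigenvectors $x_\pm$ and right eigenvectors $y_\pm$ for the eigenvalues $\pm1$:
\begin{align*}
x_+&=(-1,-1,0,0,1,1),&y_+&=(-3,-3,1,1,2,0)^{\mathsf T},\\
x_-&=(2,2,-1,-1,7,-3),&y_-&=(0,0,0,0,1,-1)^{\mathsf T}.
\end{align*}
The direct summand $\{x\in\Z^6:x_5=x_6\}$ is $A$-invariant. The map $x\mapsto(x_1+x_5,x_2+x_5,x_3,x_4)$ sends it onto $\Z^4$ and intertwines $A$ and $B$. So $G_Y$ is a quotient of a closed submodule of $G_X$, and the eigenvalues of $A$ are $9,-3,-3,-3,1,-1$. Both subshifts have the set of periods $\{2,3,\dots\}$. The hypotheses of the conjecture are therefore satisfied.

Suppose that a closed submodule $H$ with $\tr_1H=0$ maps onto $G_Y$. Its eigenvalues include those of $B$, and either both or neither of $\pm1$. So either $H=G_X$, or $H$ is generated by the integer vectors annihilating $y_+$ and $y_-$. Now
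\[
A-I\equiv\begin{pmatrix}
1&1&1&1&0&0\\1&1&1&1&0&0\\1&1&1&1&0&0\\1&1&1&1&0&0\\0&0&1&1&1&1\\0&0&1&1&1&1
\end{pmatrix}\pmod2 .
\]
Modulo $2$, its rows are combinations of $x_+$ and $x_-$, and its columns are combinations of $y_+$ and $y_-$. In the first case, the epimorphism kills $x_\pm$, since $\pm1$ are not eigenvalues of $B$. In the second case, $H(A-I)\subset2G_X\cap H=2H$. In both cases, $B$ acts as the identity on $G_Y/2G_Y$. This is false: $\det B$ is odd, so $G_Y/2G_Y=(\Z/2\Z)^4$, and $B\not\equiv I\pmod2$.

By Theorem~\ref{t:factor}, $Y$ is not a factor of $X$. Nor is $X$ a factor of $Y$, since $G_X$ has larger rank. In particular, $X\sqcup Y$ satisfies the Garden of Eden theorem.
\end{example}

\begin{example}[Proof of Theorem~\ref{t:smale}]
Let $\T=\mathbb R/\Z$, and let $K=(\N\times\T)\cup\{\infty\}$ be the one-point compactification, where $0\in\N$. Define $g\colon K\to K$ by
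\[
g(\infty)=\infty,\qquad g(0,s)=(0,2s),\qquad g(n,s)=(n-1,s)\quad(n\geq1).
\]
Give the circle $\{n\}\times\T$ length $2^{-n}$, and put its points at distance $2^{-n}$ from $\infty$ and from all points of the later circles. Then $g$ is a surjective local homeomorphism that doubles all small distances. The natural extension of such an expanding map is a Smale space \cite[Chapter~7]{Ruelle}. Here it is
\[
X=\{(x_i)_{i\in\Z}\in K^\Z: x_{i+1}=g(x_i)\text{ for all }i\},
\]
with the shift. It is the disjoint union of a fixed point, the dyadic solenoid $\Sigma$ of sequences in $\{0\}\times\T$, and clopen circles $S_j$, $j\in\Z$. The point of $S_j$ with parameter $s\in\T$ satisfies $x_{j-n}=(n,s)$ for all $n\geq0$. Thus $X$ is one-dimensional. The union of the $S_j$ is dense, and it consists of wandering points since $\sigma S_j=S_{j-1}$. Antipodal points of $S_j$ are homoclinic: their coordinates agree for $i>j$ and tend to $\infty$ as $i\to-\infty$.

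The map $(n,s)\mapsto(n,2s)$ commutes with $g$ and so induces an endomorphism of $X$. This endomorphism doubles each $S_j$ and is the shift on $\Sigma$. It is surjective and identifies antipodal points. Hence $X$ is not Moore.

Let $\tau$ be a pre-injective endomorphism of $X$. The connected set $\tau(S_0)$ is not a point, so it lies in $\Sigma$ or in some $S_j$. Recall that every continuous real function on a circle takes equal values at some pair of antipodal points.

Suppose that $\tau(S_0)\subset\Sigma$. The coordinates of $\tau$ are then circle maps whose degrees satisfy $d_{i+1}=2d_i$ for all $i\in\Z$. All these degrees vanish, so the coordinates lift to real functions $\phi_i$, and each $\phi_{i+1}-2\phi_i$ is constant. Two antipodal points with the same value of $\phi_0$ then have the same image under $\tau$, a contradiction.

Hence $\tau(S_0)\subset S_j$ for some $j$. For the same reason, $\tau(S_0)$ is not contained in an arc, so it equals $S_j$. The image of $\tau$ is closed and invariant, so it contains all the circles and equals $X$. Thus $X$ is Myhill.\qed
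\end{example}

\section{Open questions}

Conditions (M1) and (M2), and the lower entropy part of (M3), can be checked by finite computations on a presenting graph. If the eigenvalues of $G_X$ are simple, then $G_X$ has only finitely many closed submodules. In general it may have infinitely many, and we have not shown that the criterion of Theorem~\ref{t:factor} is algorithmic.

\begin{question}
Given two primitive matrices, is it decidable whether the dimension module of one is an admissible subquotient of that of the other?
\end{question}

By Theorem~\ref{t:myhill}, a positive answer would make the Myhill property decidable for subshifts of finite type. The corresponding classification problems for sofic subshifts, raised in \cite{CCS}, are not addressed here. For Smale spaces, Theorem~\ref{t:smale} rules out the expected answer without providing another one.

\begin{question}
Which Smale spaces are surjunctive, and which satisfy the Garden of Eden theorem?
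\end{question}

\begin{thebibliography}{99}

\bibitem{Ashley} J.~Ashley, \emph{Resolving factor maps for shifts of finite type with equal entropy}, Ergodic Theory Dynam. Systems 11 (1991), 219--240.

\bibitem{BPR} J.~Berstel, D.~Perrin, and C.~Reutenauer, \emph{Codes and automata}, Cambridge University Press, 2010.

\bibitem{Boyle83} M.~Boyle, \emph{Lower entropy factors of sofic systems}, Ergodic Theory Dynam. Systems 3 (1983), 541--557.

\bibitem{Boyle} M.~Boyle, \emph{Open problems in symbolic dynamics}, in Geometric and probabilistic structures in dynamics, Contemp. Math. 469, Amer. Math. Soc., 2008, 69--118.

\bibitem{BH} M.~Boyle and D.~Handelman, \emph{The spectra of nonnegative matrices via symbolic dynamics}, Ann. of Math. 133 (1991), 249--316.

\bibitem{BW} M.~Boyle and J.~B. Wagoner, \emph{Positive algebraic $K$-theory and shifts of finite type}, in Modern dynamical systems and applications, Cambridge University Press, 2004, 45--66.

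\bibitem{CC} T.~Ceccherini-Silberstein and M.~Coornaert, \emph{A Garden of Eden theorem for Smale spaces}, Mosc. Math. J. 25 (2025), 479--494.

\bibitem{CCS} T.~Ceccherini-Silberstein, M.~Coornaert, and V.~Salo, \emph{On surjunctive and injunctive subshifts of finite type}, arXiv:2606.17757 (2026).

\bibitem{Harbater} D.~Harbater, \emph{Convergent arithmetic power series}, Amer. J. Math. 106 (1984), 801--846.

\bibitem{KOR} K.~H. Kim, N.~S. Ormes, and F.~W. Roush, \emph{The spectra of nonnegative integer matrices via formal power series}, J. Amer. Math. Soc. 13 (2000), 773--806.

\bibitem{KMT} B.~Kitchens, B.~Marcus, and P.~Trow, \emph{Eventual factor maps and compositions of closing maps}, Ergodic Theory Dynam. Systems 11 (1991), 85--113.

\bibitem{Krieger} W.~Krieger, \emph{On the subsystems of topological Markov chains}, Ergodic Theory Dynam. Systems 2 (1982), 195--202.

\bibitem{LM} D.~Lind and B.~Marcus, \emph{An introduction to symbolic dynamics and coding}, second ed., Cambridge University Press, 2021.

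\bibitem{moore} E.~F. Moore, \emph{Machine models of self-reproduction}, Proc. Symp. Appl. Math. 14, Amer. Math. Soc., 1963, 17--34.

\bibitem{myhill} J.~Myhill, \emph{The converse of Moore's Garden-of-Eden theorem}, Proc. Amer. Math. Soc. 14 (1963), 685--686.

\bibitem{Ruelle} D.~Ruelle, \emph{Thermodynamic formalism}, second ed., Cambridge University Press, 2004.

\bibitem{ST} V.~Salo and I.~T\"orm\"a, \emph{Complexity of conjugacy, factoring and embedding for countable sofic shifts of rank 2}, arXiv:1408.6695 (2014).

\end{thebibliography}
\end{document}
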